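# Pin-Structures, Winding Numbers, and Counts of Real Curves in All Genera

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Zinger compared Welschinger's sign of a real rational curve in a real symplectic fourfold with the sign determined by a Pin-structure. We extend this comparison to separating curves of every genus. For monotone fourfolds, we then show that the signed counts become invariant once curves of lower genus are added with explicit weights. These weights are products of winding numbers around the real constraints that the curves miss. This gives Welschinger-type invariants of $\mathbb P^2$ in every genus and degree.

## 1 Introduction

Welschinger's invariants [W1] are signed counts of real rational curves through points in a real symplectic fourfold. Solomon [So] recast them in terms of orientations determined by Pin-structures. The exact relation between the two signs was found by Chen and Zinger [CZ, Theorem 13.1].

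In positive genus, the count with Welschinger's signs depends on the points, already in $\mathbb P^2$ [IKS, Theorem 3.1]. The known invariants avoid this problem by restricting the setting. Solomon [So] fixes the conformal structure of the domain. Shustin [Sh] counts genus $g$ curves on del Pezzo surfaces whose real locus has at least $g+1$ components; the symplectic version of his invariants is left as a hypothesis in [Br]. Itenberg and Shustin [IS] count curves of genus at most 2 relative to a toric boundary. The all-genus theories of [GZ] and [ES, SZ] concern odd complex dimensions, and the even-dimensional theory of [KS] concerns genus 0.

The present paper extends both the sign comparison and the invariance to all genera, with no need for several real components. The idea of repairing a count by topologically weighted disconnected curves appears in dimension six in [W2, ES, SZ]. Winding numbers enter real curve counts with tangency conditions in [LP]. The 2-chains used below go back to Rokhlin [Ro]. Our quadratic weight was suggested by the loop equation of two-dimensional Yang–Mills theory [MM], which is not used in the proofs.

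The results are stated in Section 1.1 and illustrated in Section 1.2. Section 2 proves the sign comparison. Section 3 deduces the invariance from two propositions, which are proved in Section 4.

### 1.1 Definitions and main theorems

Let $(X,\omega,\phi)$ be a compact connected real symplectic fourfold and $Y$ be a nonempty union of components of $X^\phi$. Let $J$ be an $\omega$-tame almost complex structure with $\phi^*J=-J$. For a simple $J$-holomorphic curve $C$ of class $B$ and genus $g$, put
$$\ell(C)=c_1(B)+g-1 .$$
We call a curve *nodal* if it is immersed and has only transverse double points.

A *half* is a $J$-holomorphic map $u:(\Sigma,\partial\Sigma)\to(X,Y)$ from a connected surface with nonempty boundary whose double is simple. The double is a separating real curve $C$, which has two halves $u$ and $\bar u$. If $\Sigma$ has genus $\gamma(u)$ and $h$ boundary circles, then $g=2\gamma(u)+h-1$. The curve is *maximal* if $\gamma(u)=0$. We denote by $b\in H_1(Y;\mathbb Z_2)$ the class of $u|_{\partial\Sigma}$. If $C$ is nodal, $\delta_E(u)$ is the number of its isolated real nodes. This is the number of interior points of $\Sigma$ mapped to $X^\phi$.

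Suppose $\Sigma$ carries $k_u$ boundary and $l_u$ interior marked points. A boundary circle $\alpha$ is *balanced* if $\langle w_1(Y),\alpha\rangle$ plus the number of marked points on $\alpha$ is odd. Since $\langle w_1(Y),b\rangle\equiv c_1(B)$ and $h\equiv g-1$ mod 2,
$$\#\{\text{unbalanced circles}\}\equiv k_u-\ell(C)\pmod 2. \tag{1.1}$$
We call $u$ a *balanced half* if $k_u+2l_u=\ell(C)$ and all circles are balanced. For $g=0$, the second condition follows from the first.

Let $\lambda(u)$ be the determinant line of the linearized problem in which the domain varies and the images of the marked points stay fixed. It is the product of three factors:

- the twisted determinant of $u^*TX$ of [CZ, Theorem 7.1(b)];
- complex lines;
- the orientation line of the Deligne–Mumford space of marked surfaces with ordered boundary circles.

A $\mathrm{Pin}^-$-structure $\mathfrak p$ on $Y$ and an orientation of this space thus orient $\lambda(u)$, continuously in the balanced half $u$. If $u$ is regular, $\lambda(u)$ also has a tautological orientation. The ratio of the two is the sign $\mathfrak s_{\mathfrak p}(u)$.

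If $u$ is an immersion with normal bundle $N$, let $M$ be $N$ twisted down by the marked points. The linearized problem then reduces to a real Cauchy–Riemann operator $D$ on $M$. For a balanced half, $D$ has index 0 and the boundary condition $M_{\mathbb R}$ is unorientable over every circle. In this situation $\lambda(D)$ has a canonical orientation; see Section 2.1. If $D$ is invertible, we denote by $\vartheta(u)=\pm1$ the ratio of the canonical and tautological orientations. We set
$$\mathfrak s(u)=(-1)^{\delta_E(u)}\vartheta(u).$$

Let $\mu_{\mathfrak p}$ be the quadratic function of [CZ, Theorem 11.1], recalled in Section 2.2. As in [CZ], put
$$\mathrm{ws}_{\mathfrak p}(B,b)=\tfrac12\big(c_1(B)^2+B^2\big)+\mu_{\mathfrak p}(b)\in\mathbb Z_2 .$$

**Theorem 1.1.** *The Deligne–Mumford spaces can be oriented, independently of $X$, $J$, and $\mathfrak p$, so that*
$$\mathfrak s_{\mathfrak p}(u)=(-1)^{\mathrm{ws}_{\mathfrak p}(B,b)+l_u-1+\delta_E(u)}\,\vartheta(u) \tag{1.2}$$
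*for every regular nodal balanced half $u$ of any genus. Furthermore, $\vartheta(\bar u)=\vartheta(u)$. If the curve is maximal, then $u$ is automatically regular and $\vartheta(u)=1$.*

For $g=0$, (1.2) is the formula of [CZ, Theorem 13.1], where the orientation of the Deligne–Mumford space is also made explicit. Example 1.7 shows that $\vartheta$ cannot be dropped in general.

We call $(X,\omega)$ *monotone* if $c_1(X,\omega)$ is a positive multiple of $[\omega]$. Every real del Pezzo surface admits such a real symplectic form. Fix points $p_1,\dots,p_k\in Y$ and conjugate pairs $\{q_j,\phi(q_j)\}\subset X-X^\phi$ with $j=1,\dots,l$. A *configuration* is a tuple $\mathbf u=(u_1,\dots,u_m)$, $m\ge0$, of balanced halves whose marked points are mapped to these constraints so that

- each pair is used by exactly one interior marked point, and
- each $p_i$ is used by at most one boundary marked point.

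Suppose no component of $Y$ is a torus. Let $\beta\in H_2(X,Y;\mathbb Z)$ be a class with torsion boundary. Each orientable component of $Y$ has nonzero self-intersection number. A configuration $\mathbf u$ of class $\beta$ therefore determines a unique rational 2-chain $w$ in $Y$ such that $\partial w=\partial\mathbf u$ and the cycle $\mathbf u-w$ is orthogonal to every orientable component of $Y$.

The multiplicity $w(p)$ of $w$ at a point $p$ off the boundary is the *winding number*. Its sign depends on a local orientation of $Y$, but its square does not. Define
$$Z_\beta=\sum_{m\ge0}\frac1{m!}\sum_{(u_1,\dots,u_m)}\ \prod_{a=1}^m 2^{1-\gamma(u_a)}\mathfrak s(u_a)\prod_{p_i\text{ unused}}\Big(-\frac{w(p_i)^2}{2}\Big), \tag{1.3}$$
where the inner sum is over the configurations of class $\beta$.

**Theorem 1.2.** *Let $(X,\omega,\phi)$ be monotone and $Y,\beta$ be as above. For generic $J$ and constraints, the sum (1.3) is finite. It depends only on $\beta$, $l$, and the number of points $p_i$ in each component of $Y$.*

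Tori are treated in Remark 3.4.

Suppose now that every component of $Y$ is $S^2$ or $\mathbb{RP}^2$. Each half $u_a$ then has its own chain $w_a$, and
$$-\tfrac12w(p_i)^2=-\tfrac12\sum_a w_a(p_i)^2-\sum_{a<a'}w_a(p_i)\,w_{a'}(p_i).$$
This expands (1.3) into a sum over graphs whose vertices are the halves and whose edges are the unused points. For $B\in H_2(X;\mathbb Z)$ and $g\ge0$ with $k+2l=c_1(B)+g-1$, let $N_{g,B}$ be one quarter of the sum of the terms with connected graphs, taken over all $\beta$ that double to $B$.

**Theorem 1.3.** *Let $(X,\omega,\phi)$ be monotone and $Y$ be a union of spheres and projective planes. Then $N_{g,B}$ is invariant in the sense of Theorem 1.2, and*
$$N_{g,B}=\sum_C2^{-\gamma(C)}(-1)^{\delta_E(C)}\vartheta(C)+\big(\text{terms involving only curves of genus}<g\big). \tag{1.4}$$
*The sum is over the balanced separating real curves of genus $g$ and class $B$ that pass through all the constraints and have their real circles in $Y$. In particular, maximal curves enter with Welschinger's signs, and $N_{0,B}$ is Welschinger's invariant.*

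The same argument establishes the invariants of [Sh], for the sign $(-1)^{\delta_E}$, in the monotone symplectic setting.

**Theorem 1.4.** *Let $(X,\omega,\phi)$ be monotone and $Y_0,\dots,Y_g$ be distinct components of $X^\phi$ of any topology. Consider the balanced real curves of genus $g$ and class $B$ that pass through $c_1(B)+g-1$ points and have one real circle in each $Y_r$. The sum of $(-1)^{\delta_E}$ over these curves is invariant in the sense of Theorem 1.2.*

Theorem 1.1 holds in every fourfold. We use monotonicity only to control multiple covers, and we do not prove Theorems 1.2–1.4 without it. Because of the correction terms, $N_{g,B}$ is rational and is not by itself a lower bound for the number of genus $g$ curves.

### 1.2 Basic examples

We use integrable $J$ and generic points. The curves appearing in Examples 1.5 and 1.6 are regular and nodal, so a small perturbation of $J$ does not change the sums.

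**Example 1.5.** Take plane cubics with $g=1$, $k=1$, and $l=4$. The four pairs determine a pencil. Its member through $p=p_1$ is balanced exactly when $p$ lies on an oval. A rational member has $|w|=3/2$ inside its loop, if it has one, and $|w|=1/2$ elsewhere. Welschinger's count of the rational members is 0. Thus
$$N_{1,3}=\mathbf 1\{p\text{ lies on an oval}\}-\#\{\text{rational members whose loop encloses }p\}.$$
The first term alone is not invariant. Taking $p$ near the ninth base point gives $N_{1,3}=0$.

The same computation applies to $B=-K$ and $Y=\mathbb{RP}^2$ on a del Pezzo surface of degree 1 with real locus $\mathbb{RP}^2\sqcup nS^2$. The signed count of the rational members is now $1-\chi(X^\phi)=-2n$, so $N_{1,-K}=n/4$.

**Example 1.6.** Take plane conics with $g=1$, $k=6$, and $l=0$. Let $n$ be the number of points enclosed by the conic through the other five. There are 45 pairs of lines determined by disjoint pairs of the points. Let $n_+$ be the number of those for which the two remaining points lie in the same component of the complement. Then
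$$N_{1,2}=-\frac n2+\frac{n_+-(45-n_+)}4 .$$
For six points near a conic, $(n,n_+)=(3,27)$. For a regular pentagon with its center, $(n,n_+)=(6,30)$. Both give $N_{1,2}=3/4$.

**Example 1.7.** Let $C$ be a smooth plane quartic with two nested ovals; it is separating with $\gamma=1$. Choose points $r_1,r_2$, one on each oval. Mark $C$ by a general real divisor in the very ample system $|N-r_1-r_2|$. This marking is balanced, and $M\approx\mathcal O(r_1+r_2)$ has $h^0=h^1=1$.

The product of the generators of $H^0(M)$ and $H^0(K_C-M)$ vanishes only on the line $r_1r_2$. Moving a real marked point therefore moves $M$ transversally across the theta divisor. This changes $\vartheta$, but not $B$, $b$, or $\delta_E$.

## 2 Orientations for normal operators

We recall the canonical orientation in Section 2.1 and compute its behavior under three modifications. Theorem 1.1 is proved in Section 2.2.

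### 2.1 Line bundle pairs

Let $(M,M_{\mathbb R})$ be a line bundle pair over a possibly disconnected bordered surface $\Sigma$, and let $D$ be a real Cauchy–Riemann operator on it. Call a boundary circle *odd* if $M_{\mathbb R}$ is unorientable over it. Assume that all circles are odd, except possibly for one circle $\alpha_0$ over which an orientation $\mathfrak o$ of $M_{\mathbb R}$ is given.

Pinch off a collar of each circle, obtaining a closed surface with disks attached at interior nodes. Extend the pair over this degeneration with Maslov index $-1$ on the disks with odd boundary and Maslov index 0 on the disk bounded by $\alpha_0$. The operators on the former disks are invertible. The operator on the latter is onto, and its kernel is a line oriented by $\mathfrak o$. The closed part and the fibers at the nodes have complex orientations. Together these give the *canonical orientation* of $\lambda(D)$.

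This is the intrinsic orientation of [CZ, Section 9.1]. By [CZ, Propositions 9.1 and 9.2], it is independent of the choices, continuous in families, and compatible with disjoint unions and interior nodes. If all circles are odd and the index is 0, it is the same for the two halves of the double [CZ, Proposition 9.1(2)]. It is also compatible with twisting at an interior point, since that point can be placed on the closed part.

The first claim of the next lemma is a case of automatic transversality; compare [HLS] and the proof of [Sh, Theorem 1].

**Lemma 2.1.** *If $\Sigma$ is connected of genus 0, all circles are odd, and $D$ has index 0, then $D$ is invertible. Its canonical and tautological orientations agree.*

*Proof.* The Maslov index is $h-2$. The zeros of a nonzero element of $\ker D$ have positive multiplicities adding up to $h-2$, with the interior zeros counted twice. Each of the $h$ circles would contain a zero, so $\ker D=0$.

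After pinching, the sphere carries $\mathcal O(h-1)$. Evaluating its sections at the $h$ nodes is a complex isomorphism, so the two orientations agree on the pinched surface. The agreement persists under smoothing, and then under any deformation through invertible operators. ∎

Suppose $\alpha_0$ is present. We define a new pair $M^+$ and a real line $L$ in three situations.

- **(a)** $a\in\alpha_0$, $M^+=M(a)$, and $L$ is the fiber of $M^+_{\mathbb R}$ at $a$.
- **(b)** Distinct points $a,a'\in\alpha_0$ are joined into a boundary node. The pair $M^+$ is $M(a+a')$ with its real fibers at $a$ and $a'$ identified to a line $L$. We assume that the two circles produced by smoothing the node are odd.
- **(c)** The same as (b), but with $a'$ on another circle. The circle produced by smoothing is then odd.

Let $D^+$ be an operator on $M^+$. In (b) and (c), we orient $\lambda(D^+)$ by continuity from the smoothing. Let $z$ be a holomorphic coordinate centered at $a$ which is real and increasing along the boundary. We orient $L$ by the section $e/z$, where $e$ is a section of $M$ that is positive for $\mathfrak o$. Evaluation in $L$ gives an isomorphism
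$$\lambda(D^+)\approx\lambda(D)\otimes L. \tag{2.1}$$

**Lemma 2.2.** *The isomorphism (2.1) reverses the orientations in all three situations.*

*Proof.* Pinching off the collars adds the same complex or invertible factors to both sides. We may therefore assume that $\Sigma$ is a disk of Maslov index 0, together with a disk of Maslov index $-1$ in (c).

Identify the first disk with the closed upper half-plane and $M$ over it with the trivial pair, oriented by the section 1. Then $\ker D$ is spanned by 1, and $\ker D^+$ has a basis $(1,f)$. In the three situations, the restriction of $f$ to the first disk is
$$\frac1{z-a},\qquad \frac1{z-a}+\frac c{z-a'},\qquad \frac1{z-a}.$$
Here $c>0$, because $f$ must have an odd number of zeros on each of the two loops in (b). The basis $(1,f)$ is positive for the right-hand side of (2.1).

Let $q$ be an interior point of the first disk. Apply Lemma 2.1 to $M^+(-q)$, on the smoothing in (b) and (c). It shows that the canonical orientation of $\ker D^+$ is the pullback of the complex orientation by the evaluation at $q$. Since $\operatorname{Im}f(q)<0$, the basis $(1,f)$ is negative for this orientation. ∎

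### 2.2 Proof of Theorem 1.1

The last two claims follow from Section 2.1. We prove (1.2) as an identity between orientations of $\lambda(u)\approx\lambda(D)$, for every nodal balanced half, regular or not.

Let $\alpha$ be an immersed loop in $Y$ with $\delta(\alpha)$ transverse double points. The structure $\mathfrak p$ and the standard framing of the circle induce a $\mathrm{Pin}^-$-structure on the normal line of $\alpha$. The element $\mathfrak t_{\mathfrak p}(\alpha)\in\mathbb Z_2$ of [CZ, Section 11.1] records whether it differs from the distinguished one. By [CZ, Theorem 11.1], $\mu_{\mathfrak p}(\alpha)=1+\mathfrak t_{\mathfrak p}(\alpha)+\delta(\alpha)$ depends only on the mod 2 class of $\alpha$, and
$$\mu_{\mathfrak p}(\alpha+\alpha')=\mu_{\mathfrak p}(\alpha)+\mu_{\mathfrak p}(\alpha')+\alpha\cdot\alpha'+\langle w_1(Y),\alpha\rangle\langle w_1(Y),\alpha'\rangle. \tag{2.2}$$
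If $Y$ is disconnected, we extend $\mu_{\mathfrak p}$ from its components by (2.2).

Let $\alpha_1,\dots,\alpha_h$ be the boundary loops of $u$. Call a sign *universal* if it depends only on the topological type of the marked domain, with its boundary circles ordered. We apply two properties of the orientations of [CZ, Theorem 7.1] to the sequence $0\to T\Sigma\to u^*TX\to N\to0$.

By the CROrient 5(b) property, the orientation of $\lambda(u)$ is a universal sign times the orientation determined by the induced $\mathrm{Pin}^-$-structure on $N_{\mathbb R}$. By the CROrient 2(b) property, replacing this structure with the distinguished one multiplies the orientation by $(-1)^{\sum_r\mathfrak t_{\mathfrak p}(\alpha_r)}$.

The resulting orientation and the canonical one are both defined for abstract pairs $(M,M_{\mathbb R})$ over marked domains. Both are natural under isomorphisms and continuous in families. Such a pair, of index 0 and odd on each circle, is unique up to isomorphism. Hence the ratio of the two orientations is universal.

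Let $o$ be the number of one-sided loops $\alpha_r$ and $\delta_H$ be the number of non-isolated real nodes. By (2.2) and the adjunction formula, modulo 2,
$$\sum_r\mathfrak t_{\mathfrak p}(\alpha_r)\equiv\mu_{\mathfrak p}(b)+h+\delta_H+\binom o2,\qquad \delta_H+\delta_E\equiv\frac{B^2-c_1(B)}2+1-g .$$
Since $h\equiv g-1$, it follows that
$$\sum_r\mathfrak t_{\mathfrak p}(\alpha_r)\equiv\mathrm{ws}_{\mathfrak p}(B,b)+\delta_E+\binom{c_1(B)+1}2+\binom o2 .$$
The last two terms are universal. Indeed, $c_1(B)=k_u+2l_u+1-g$, and $o$ is the number of circles with an even number of marked points. Thus (1.2) holds up to a universal sign, which we absorb into the orientation of the Deligne–Mumford space. ∎

## 3 Wall-crossing

Section 3.1 describes the one-parameter moduli spaces and the topological identity behind the cancellation. Theorems 1.2–1.4 are deduced in Section 3.2. From now on, $(X,\omega)$ is monotone.

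### 3.1 Main statements

Any two collections of constraints of the same type are related by a $\phi$-equivariant Hamiltonian isotopy. We may therefore fix the set $P$ of $k+2l$ points and vary only $J$, along a generic path $(J_t)_{t\in[0,1]}$. We consider only curves of area at most twice that of the given relative class.

By monotonicity, $c_1\geq 1$ on every simple curve $C$. Hence $\ell(C)\ge0$, with equality only for spheres with $c_1=1$. A *wall curve* is a real simple $J_t$-curve $C_0$ passing through $\ell(C_0)+1$ points of $P$. We then call $t$ a *wall time*.

We apply the standard transversality theory [MS, Chapter 3], [W1] to simple curves and to pairs of distinct simple curves, perturbing $J$ equivariantly. A real constraint, a real cusp, a real tangency, and a real triple point each have codimension one. This gives the following properties.

- **(G1)** A simple curve $C$ that is not a wall curve passes through at most $\ell(C)$ points of $P$. There is at most one wall curve at each time, and none at $t=0,1$.
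- **(G2)** The simple real curves with $\ell$ marked points mapped to given points of $P$ form a transversally cut out 1-manifold, in which the nodal curves are dense. The wall curves form a transversally cut out 0-manifold.
- **(G3)** A wall curve $C_0$ is nodal and contains exactly $\ell(C_0)+1$ points of $P$, none of which is a node. Every other real curve $C'$ through $\ell(C')$ points of $P$ at that time is regular, and $C_0\cup C'$ is nodal.

Let $\mathfrak M$ be the space of pairs $(t,u)$, where $u$ is a $J_t$-holomorphic balanced half whose marked points use distinct constraints. Let $\overline{\mathfrak M}$ be its Gromov closure.

A *wall half* is a half $u_0$ of a wall curve, marked at all of its constraints, that has exactly one unbalanced circle $\alpha_0$. Choose an orientation $\mathfrak o$ of $M_{\mathbb R}|_{\alpha_0}$. Denote by $v_a$ the velocity of the boundary at a point $a$. Through the map $\xi\mapsto v_a\wedge\xi$, we view $\mathfrak o$ as a local orientation of $Y$ along $\alpha_0$. It is reversed at each marked point and is continuous elsewhere.

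A *crossing* is a pair $(a,a')$, with $a\in\alpha_0$ and $a'$ a boundary point of $u_0$ or of another half, such that the two images coincide and $v_a,v_{a'}$ are independent. We set $\epsilon(a,a')=1$ if $v_{a'}\wedge v_a$ is positive for $\mathfrak o(a)$, and $\epsilon(a,a')=-1$ otherwise. If $a'\in\alpha_0$, the two circles obtained by smoothing the crossing are balanced exactly when $\mathfrak o(a')=-\mathfrak o(a)$.

**Proposition 3.1.** *There are finitely many wall times. The space $\overline{\mathfrak M}$ is a compact 1-manifold with boundary. It can be oriented so that the sign of its projection to $[0,1]$ at each regular nodal half $u$ is $\mathfrak s(u)$. Its boundary points over $(0,1)$ are precisely the maps obtained from a wall half $u_0$ by joining the two points of a crossing $(a,a')$ of one of the following kinds:*

- **(b)** *$a'\in\alpha_0$ and $\mathfrak o(a')=-\mathfrak o(a)$;*
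- **(c)** *$a'$ lies on another circle of $u_0$, or on a balanced half $u'$ that uses no constraint of $u_0$.*

*Any other point of $\overline{\mathfrak M}-\mathfrak M$ is a regular double cover of a wall curve and uses all constraints on that curve.*

**Proposition 3.2.** *For each wall half $u_0$ with an orientation $\mathfrak o$, there is a sign $\sigma$ with the following properties.*

1. *Let $p_i$ be a constraint on $\alpha_0$ and $u_i\in\mathfrak M$ be obtained by forgetting it. As $\mathfrak M$ is traversed positively through $u_i$, the boundary of the half crosses $p_i$ transversally. It moves to its left if and only if $\sigma=1$, where left refers to $\mathfrak o$ just after $p_i$.*
2. *At a boundary point of kind (b) or (c), the orientation of $\overline{\mathfrak M}$ points inward if and only if $\sigma\,\epsilon(a,a')\,\mathfrak s(u')=1$. The factor $\mathfrak s(u')$ is omitted if there is no $u'$.*

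Let $R$ be a tuple of balanced halves at the time of $u_0$ that use no constraint of $u_0$. Let $w$ be a 2-chain in $Y$ bounding $\partial u_0+\partial R$. For a constraint $p_i$ on $\alpha_0$, let $w_i$ be the average of the multiplicities of $w$ on the two sides of $\alpha_0$ at $p_i$. We compute it with respect to $\mathfrak o$ just after $p_i$.

**Lemma 3.3.** *With the last two sums taken over the crossings of $\alpha_0$ with $u_0$ and $R$, unordered in kind (b),*
$$\sum_{p_i\in\alpha_0}w_i+\sum_{\text{(b)}}\epsilon(a,a')+\frac12\sum_{\text{(c)}}\epsilon(a,a')=0. \tag{3.1}$$

*Proof.* For $x\in\alpha_0$, let $f(x)$ be the average of the multiplicities of $w$ on the two sides of $\alpha_0$, with respect to $\mathfrak o(x)$. This is a step function on a circle, so its jumps add up to zero.

At $p_i$, it changes sign and thus jumps by $2w_i$. The multiplicity of $w$ increases by 1 from the right of a boundary arc to its left. Hence $f$ jumps by $\epsilon(a,a')$ at each crossing $(a,a')$. A self-crossing of $\alpha_0$ is met twice. Its two jumps are equal if $\mathfrak o(a')=-\mathfrak o(a)$ and cancel otherwise. Dividing the sum of all jumps by 2 gives (3.1). ∎

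### 3.2 Proofs of Theorems 1.2–1.4

*Proof of Theorem 1.2.* A configuration of class $\beta$ has a bounded number of halves, each of bounded genus. By Proposition 3.1, the sum $Z_\beta(t)$ for $J_t$ is thus defined and finite for almost all $t$. Let $I=[t_-,t_+]$ be an interval whose endpoints are such times. We group the configurations over $t_\pm$ according to tuples of connected components of $\overline{\mathfrak M}|_I$.

Suppose no component of a tuple contains a point of kind (b) or (c), and none of its curves meets an unused point. The winding numbers at the unused points are then constant on the tuple. Each component has the same signed count over $t_-$ and $t_+$. Such a tuple therefore contributes equally to $Z_\beta(t_-)$ and $Z_\beta(t_+)$. In particular, $Z_\beta$ is constant between the wall times.

Let $I$ be a small interval around a wall time, with wall curve $C_0$. A balanced half that meets an unused point $p_i$ is a half of $C_0$. Marking $p_i$ turns it into a wall half with $p_i\in\alpha_0$. Hence every tuple not covered above contains a point $u_i$ as in Proposition 3.2(1) or a point of kind (b) or (c).

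In either case, the remaining halves use no constraint on $C_0$. They are regular by (G3), or by Lemma 2.1 if they are halves of $C_0$; the latter requires $\ell(C_0)=0$. They therefore extend uniquely over $I$.

We collect the contributions to $Z_\beta(t_+)-Z_\beta(t_-)$ by pairs $(u_0,R)$. Here $u_0$ is a wall half and $R$ is the tuple of the other halves, including $u'$ in kind (c). Let $\kappa$ be the product of

- the factor $2^{1-\gamma(u_0)}/|R|!$,
- the factors $2^{1-\gamma}\mathfrak s$ of the halves in $R$, and
- the factors $-w^2/2$ at the points used by neither $u_0$ nor $R$.

The factor $1/|R|!$ arises from $1/m!$ by choosing the position of the distinguished half. In kind (c), the choice of $u'$ in $R$ accounts for the extra entry.

By Proposition 3.2(1), the winding number at $p_i$ passes from $w_i+\sigma/2$ to $w_i-\sigma/2$ in the positive direction of $\mathfrak M$. This changes $-w(p_i)^2/2$ by $\sigma w_i$ and contributes $\sigma\kappa w_i$. If $\ell(C_0)=0$, several halves of $C_0$ may cross $p_i$ simultaneously. Their contributions add up, because
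$$-\tfrac12\big(w_i-\tfrac n2\big)^2+\tfrac12\big(w_i+\tfrac n2\big)^2=nw_i .$$

Smoothing a node of kind (b) does not change $\gamma$. By Proposition 3.2(2), such a node contributes $\sigma\kappa\,\epsilon(a,a')$.

Smoothing a node of kind (c) either raises $\gamma$ by 1 or merges two halves while adding their genera. In both cases, the product of the factors $2^{1-\gamma}$ is halved. Such a node therefore contributes $\frac12\sigma\kappa\,\epsilon(a,a')$.

The total contribution of $(u_0,R)$ is $\sigma\kappa$ times the left-hand side of (3.1), which vanishes. ∎

*Proof of Theorem 1.3.* Splitting a graph into its components gives the usual exponential formula. It expresses $Z_\beta$ as the sum of the connected terms plus products of connected sums for classes of smaller area and subsets of the constraints. By Theorem 1.2 and induction on the area, all connected sums are invariant.

Consider a connected graph with $V$ vertices and $E$ edges. Its vertices use all but $E$ of the $k+2l$ points, so $g=\sum_ag_a+(E-V+1)$. The graphs with one vertex and no edges give the first sum in (1.4), since each curve has two halves.

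Replacing $u_a$ by $\bar u_a$ preserves $B$ and $\mathfrak s(u_a)$ and negates $w_a$. Hence the graphs with a vertex of odd valence cancel. This includes all trees with at least one edge. Every remaining graph with an edge has $E-V+1\ge1$, so $g_a<g$ for all $a$. ∎

*Proof of Theorem 1.4.* Take $Y=Y_0\cup\dots\cup Y_g$. Consider the components of $\overline{\mathfrak M}$ that consist of halves of genus 0 with one circle in each $Y_r$, using all the constraints. On these components $\vartheta=1$.

Smoothing a node of kind (b) gives two circles in the same $Y_r$. Joining two circles of $u_0$ gives $\gamma>0$. Thus every boundary point over $(0,1)$ involves a second half $u'$. Replacing $u'$ by $\bar u'$ pairs up these boundary points. It reverses $\epsilon(a,a')$ and preserves $\mathfrak s(u')$, so their contributions cancel by Proposition 3.2(2). ∎

**Remark 3.4.** Let $Y$ be a torus and $\partial\beta=0$, so that $w$ is defined only up to a constant. Fix an integer $\nu\ge k/2$. For the set $T$ of unused points, put $j=|T|-\nu$ and $A_n=\sum_{i\in T}s_iw(p_i)^n$, where the $s_i$ are formal variables. Replace the last product in (1.3) by the coefficient $\Phi_T$ of $\prod_{i\in T}s_i$ in
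$$\frac{(-1/2)^j}{j!}A_0^{\nu-j}\big(A_0A_2-A_1^2\big)^j ,$$
with $\Phi_T=0$ if $j<0$. This weight is unchanged by adding a constant to $w$. It satisfies
$$\Phi_{T\cup\{i\}}=-\tfrac12w(p_i)^2\,\Phi_T+w(p_i)\Psi_T+\Psi'_T,$$
with $\Psi_T,\Psi_T'$ independent of $i$. The circle $\alpha_0$ carries an even number of points, at which $\mathfrak o$ alternates. The contributions of $\Psi_T$ at a wall thus cancel, and the proof of Theorem 1.2 shows that the modified sum is invariant.

## 4 Proofs of Propositions 3.1 and 3.2

The first proposition follows from a dimension count and the adjunction formula. The second follows from Lemma 2.2 and an examination of the neck of a glued curve.

### 4.1 Compactness

Let $F$ be the Gromov limit of a sequence of doubles of elements of $\mathfrak M$, with the marked points forgotten. Let $g$ and $\ell$ be their genus and number of constraints. The nonconstant components of $F$ cover distinct simple curves $C_j$ with total multiplicities $m_j$. Let $2r$ be the total ramification of these covers.

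Let $e$ be the number of nodes between nonconstant components, plus the sum of $g_G+n_G-1$ over the maximal connected contracted subcurves $G$. Here $g_G$ is the arithmetic genus of $G$ and $n_G$ is the number of its attaching nodes. By stability, $g_G+n_G-1\ge1$, with equality only if $g_G=n_G=1$.

The Riemann–Hurwitz formula gives $\ell=\sum_jm_j\ell(C_j)+r+e$. By (G1), $\ell\le\sum_j\ell(C_j)+\iota$, where $\iota=1$ if one of the $C_j$ is a wall curve and $\iota=0$ otherwise. Thus
$$\sum_j(m_j-1)\ell(C_j)+r+e\le\iota. \tag{4.1}$$

If the left-hand side is 0, the domain of $F$ is smooth. The map $F$ is then simple, because a sphere has no nontrivial unramified covers. For a limit of wall curves, (4.1) holds with $\iota-1$ on the right. So the wall curves form a compact set, which is finite by (G2).

It remains to consider the case when the left-hand side of (4.1) is 1. A wall curve $C_0$ is then among the $C_j$. We first note that

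$(*)$ *if $\ell(C_0)=0$, then $F$ does not factor through a degree 2 map onto the normalization of $C_0$.*

Indeed, suppose the sphere $C_0$ has $\delta$ double points, so that $[C_0]^2=2\delta-1$. By adjunction, a simple curve of class $2[C_0]$ has at most $4\delta-2$ double points, counted with multiplicity. A simple curve close to such an $F$ would have at least four near each of the $\delta$ double points of $C_0$. This proves $(*)$.

*Case $r=e=0$.* The map $F$ is an unramified double cover of $C_0$, and $\ell(C_0)=1$. Hence $C_0$ has genus 1 and $\ell=2$. The limiting half is an immersed balanced annulus that uses all constraints on $C_0$. It is regular by Lemma 2.1, and its marked points exclude automorphisms. It is therefore an interior point of $\overline{\mathfrak M}$.

*Case $r=1$.* The map $F$ is a cover of a sphere with $\ell(C_0)=0$ and has two ramification points. Its degree is thus 2, contrary to $(*)$.

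*Case $e=1$.* Each nonconstant component is simple. Suppose a contracted subcurve of genus 1 is attached to $C_0$. Then $C_0$ has genus $g-1$, and so has one more double point than adjunction allows in genus $g$. All these transverse double points would persist in the nearby simple curves, which is impossible.

Thus $F$ has no contracted components and exactly one node, which is real. Its normalization consists of $C_0$ and possibly a second curve $C'$ through $\ell(C')$ other constraints. The equality $C'=C_0$ is possible only if $\ell(C_0)=0$. By (G3) and $(*)$, the two branches at the node are transverse, and the image of the node is not in $P$.

If the two branches were conjugate, the vanishing cycle would be a boundary circle of the halves. This circle would be contractible in $Y$ and carry no marked points, so it would be unbalanced. Hence both branches are real, and the limiting half has one boundary node.

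Smoothing this node either splits one circle in two or merges two circles. Since the smoothing is balanced, the normalization has exactly one unbalanced circle, and this circle passes through the node. By (1.1), it belongs to the half of $C_0$. The limit is therefore of kind (b) or (c).

Conversely, every map of kind (b) or (c) has no automorphisms. It is a regular point of its zero-dimensional stratum, by (G2), (G3), Lemma 2.1 when $C'=C_0$, and the transversality of the crossing. By the gluing theorem for a boundary node [Liu], [FOOO, Chapter 7], it has a neighborhood homeomorphic to $[0,1)$ in the space of stable maps. The glued maps are balanced. They are simple, since by (4.1) the only other possibility is a cover of the normalization of $C_0$.

Finally, the orientation line of $\overline{\mathfrak M}$ at a map with smooth domain is $\mathbb R\otimes\lambda(u)$. We orient it by a $\mathrm{Pin}^-$-structure and multiply by the locally constant sign $(-1)^{\mathrm{ws}_{\mathfrak p}(B,b)+l_u-1}$. By Section 2.2, at the nodal halves this orientation is $(-1)^{\delta_E}$ times the canonical one. By continuity, the same holds at all immersions, with $\delta_E$ read as the mod 2 intersection number of the interior with $X^\phi$. ∎

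### 4.2 Signs at the walls

Let $D$ be the operator on $M$ for the wall half $u_0$; it has index $-1$. Let $\widetilde D(\dot t,\xi)=D\xi+\dot t\,\eta$, where $\eta$ is the normal component of the variation of the Cauchy–Riemann equation in $t$. By (G2), $\widetilde D$ is invertible. Orient $\lambda(\widetilde D)=\mathbb R\otimes\lambda(D)$ by $(-1)^{\delta_E(u_0)}$ times the canonical orientation determined by $\mathfrak o$. Define $-\sigma$ to be the ratio of this orientation to the tautological one.

For each modification $M^+$ of Section 2.1, the operator $\widetilde D^+$ is onto and the evaluation $\ker\widetilde D^+\to L$ is an isomorphism. Orient $\ker\widetilde D^+$ by $(-1)^{\delta_E}$ times the canonical orientation, with $\delta_E$ summed over the halves involved. By Lemma 2.2, the evaluation then has sign $\sigma$. If a second half $u'$ is involved, it has sign $\sigma\mathfrak s(u')$.

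In situation (a), $\ker\widetilde D^+=T_{u_i}\mathfrak M$ and $L$ is the normal line to the boundary at $p_i$. The positive direction of $L$ is to the left with respect to $\mathfrak o$ just after $p_i$. This proves (1).

For (2), let $y$ be the image of the node. Choose coordinates on $X$ near $y$ in which $Y$ is $\mathbb R^2$ and the almost complex structure at $y$ is standard. Let $z,z'$ be coordinates centered at $a,a'$ as in Section 2.1. The neck of a glued half is given by $zz'=-\tau$ with $\tau>0$. The usual decay estimate on necks gives
$$u_\tau=y_\tau+zv_a+z'v_{a'}+o(|z|+|z'|), \tag{4.2}$$
together with the first derivatives in the cylindrical metric. Thus $u_\tau$ is an immersion, and the interior of the neck misses $Y$. In particular, $\delta_E(u_\tau)$ is the sum of $\delta_E$ over the limiting halves.

The map $\xi\mapsto du_\tau\wedge\xi$ identifies the normal bundle of $u_\tau$ with $u_\tau^*\Lambda^2_{\mathbb C}TX\otimes T^*\Sigma$. This bundle extends over the node, where its second factor is generated by $dz/z=-dz'/z'$. After twisting by the marked points, the limit is the pair $M^+$ of situation (b) or (c). The residue at $a$ identifies $L$ with $\Lambda^2T_yY$, oriented by $\mathfrak o(a)$.

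The full linearized operator $D_u$ differs from the $(0,1)$-part of a complex connection by a zeroth-order term of size $O(|du|)$. It also satisfies $D_u\circ du=du\circ\bar\partial$. Applying the Leibniz rule to $du\wedge\xi$, with $\xi$ orthogonal to the curve, shows that the normal operator is $\bar\partial+O(|du|)$ in the above frame. The extended operators of the glued halves therefore converge to $\widetilde D^+$ in the sense of linear gluing. Their oriented kernels converge as well.

It follows that the normal component $\xi$ of a suitably normalized positive tangent vector to $\mathfrak M$ at $u_\tau$ satisfies
$$du_\tau\wedge\xi=\big(\varrho+o(1)\big)\frac{dz}z$$
uniformly on the neck. Here $\varrho\in\Lambda^2T_yY$ is nonzero, and it is positive for $\mathfrak o(a)$ exactly when $\sigma\mathfrak s(u')=1$.

For the model curve $zv_a-(\tau/z)v_{a'}$, increasing $\tau$ moves the two boundary arcs apart. This variation is $\xi=-v_{a'}/z$, and it satisfies
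$$du\wedge\xi=(v_{a'}\wedge v_a)\frac{dz}z .$$
By (4.2), the two boundary arcs of the neck of $u_\tau$ thus move apart if $\varrho$ is a positive multiple of $v_{a'}\wedge v_a$. Otherwise, they move toward each other. They meet at the boundary point of $\overline{\mathfrak M}$, so the inward direction is the one in which they move apart. The orientation therefore points inward exactly when $\sigma\,\epsilon(a,a')\,\mathfrak s(u')=1$. ∎
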